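\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ff}{\mathfrak f}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathfrak U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}

\newcounter{theo}\newcounter{prop}\newcounter{lemm}\newcounter{defi}
\newcommand{\Theorem}{\medskip\refstepcounter{theo}\noindent{\bf Theorem \arabic{theo}. }}
\newcommand{\Prop}{\medskip\refstepcounter{prop}\noindent{\bf Proposition \arabic{prop}. }}
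\newcommand{\Lemma}{\medskip\refstepcounter{lemm}\noindent{\bf Lemma \arabic{lemm}. }}
\newcommand{\Defi}{\medskip\refstepcounter{defi}\noindent{\bf Definition \arabic{defi}. }}
\newcommand{\Proof}{\medskip\noindent{\it Proof. }}
\newcommand{\Head}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\Sub}[1]{\medskip\noindent{\it #1}}

\begin{document}

\begin{center}
{\large\bf ON TRANSITIVE LIE ALGEBRAS OF VECTOR FIELDS\\ AND LIE'S CONJECTURE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract.} In 1893 Lie conjectured that every finite-dimensional transitive complex Lie algebra of vector fields can be written, in suitable coordinates, with coefficients that are polynomials in the coordinates and in exponentials of linear functions. This is known for at most three variables and for some special classes of algebras, see \cite{Lie, D1, D2}. We prove the conjecture for any number of variables. The vector fields that we obtain are transitive at every point of $\C^n$. The same result holds for Lie superalgebras.

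The proof also has an algebraic form: every homogeneous space of a connected complex linear algebraic group receives an \'etale morphism from a torus, and this morphism lifts to the group.

\Head{1. Preliminaries}

The ground field is $\C$. A {\it pair} $(\g,\fk)$ of codimension $n$ consists of a finite-dimensional Lie algebra $\g$ and a subalgebra $\fk$ of codimension $n$.

\Defi A {\it realization} of $(\g,\fk)$ is a homomorphism $Y\mapsto\widehat Y$ from $\g$ to the Lie algebra of vector fields $\sum a_i\,\partial/\partial x_i$, $a_i\in\C[[x_1,\dots,x_n]]$, such that $\widehat Y(0)=0$ exactly when $Y\in\fk$.

\medskip

The vectors $\widehat Y(0)$ then span $\C^n$, that is, the realization is {\it transitive}. Every finite-dimensional transitive Lie algebra of vector fields arises in this way. Denote by $\E_n$ the algebra of functions on $\C^n$ generated by the $x_i$ and the $e^{\lambda x_i}$, $\lambda\in\C$.

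\medskip
\noindent{\bf Lie's conjecture.} {\it Every pair of codimension $n$ has a realization with coefficients in $\E_n$.}
\medskip

Lie observed this property in his classification of transitive groups in three variables and suggested that it holds in general \cite{Lie}. Guillemin and Sternberg \cite{GS} proved that a formal realization always exists and is unique up to a change of coordinates, and Blattner \cite{Bl} constructed it in a coinduced module. Draisma \cite{D1} turned this construction into an explicit formula. He used it to prove the conjecture for $n\le3$ and for certain classes of pairs, such as those in which $\fk$ is joined to $\g$ by a chain of subalgebras with steps of codimension one. His survey \cite{D2} discusses the problem. To our knowledge the general case has remained open. The hard case is that of a simple $\g$ and a semisimple $\fk$ with no transitive proper subalgebra, since neither a chain nor a complementary subalgebra is then available.

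The scheme of the proof has a parallel in the paper \cite{V} of Vishnyakova, which builds on work of Koszul \cite{Kos}. There the functions on a homogeneous supermanifold are mapped to a module coinduced from $\g_{\bar0}$. This compares the supermanifold with a model, the product of a linear space and a homogeneous space of the smaller algebra $\g_{\bar0}$. The comparison map is shown to be an isomorphism by transitivity, a dimension count and the inverse function theorem, and one is free to replace the group by another transitive group. We argue inductively for ordinary Lie algebras, with a Levi or parabolic subalgebra in a role similar to that of $\g_{\bar0}$. The difficulty here is that the linear variables are not nilpotent, so the Jacobian of the comparison map can vanish. In Sections 3 and 4 we choose the linear part so that the zeros of the Jacobian can be avoided.

\Defi A smooth variety $X$ {\it admits an \'etale torus} if there is an \'etale morphism $(\C^*)^{\dim X}\to X$.

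\medskip

Vector spaces have this property, and so do connected reductive groups (use the big cell). It is preserved by products. It passes from $X'$ to $X$ whenever there is an \'etale morphism $X'\to X$.

\Lemma\label{tri} {\it Let $J_0,\dots,J_r$ be polynomials in $y_1,\dots,y_s,z_1,\dots,z_r$. Suppose that $J_0$ is a non-zero monomial in the $y_j$ and that $J_i=J_{i-1}z_i+R_i$, where $R_i$ does not involve $z_i,\dots,z_r$. Then $\{y_1\cdots y_sJ_r\ne0\}$ admits an \'etale torus.}

\Proof The functions $y_1,\dots,y_s,J_1,\dots,J_r$ map the open set where none of them vanishes isomorphically onto a torus. The inverse is given recursively by $z_i=(J_i-R_i)/J_{i-1}$. $\Box$

\Lemma\label{unit} {\it An element $f\in\E_n$ without zeros is invertible in $\E_n$.}

\Proof Write $f=e^g$ with $g$ entire. Then $\operatorname{Re}g(x)\le C(1+|x|)$, so $g$ is an affine function. $\Box$

\Head{2. Coinduced modules and charts}

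\Sub{2.1 Uniqueness of realizations.} Let $\U(\g)$ be the enveloping algebra and put
$$
\mathcal A=\Hom_{\U(\fk)}(\U(\g),\C).
$$
This is the space of linear forms on $\U(\g)$ that vanish on $\fk\,\U(\g)$. The comultiplication of $\U(\g)$ makes it an algebra, on which $\g$ acts by the derivations $(Yf)(u)=f(uY)$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal A$ is a power series algebra in $n$ variables with tangent space $\g/\fk$. The following is known \cite{GS, Bl}; the proof is the argument of \cite[2.2]{V} at a single point.

\Prop\label{uniq} {\it Any two realizations of a pair differ by a formal change of coordinates.}

\Proof Given a realization, define $\Phi:\C[[x]]\to\mathcal A$ by $\Phi(f)(u)=(\widehat uf)(0)$. This map commutes with $\g$, and by the Leibniz rule it is a homomorphism of local algebras. By transitivity it induces an isomorphism of tangent spaces. Hence it is an isomorphism. $\Box$

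\Sub{2.2 Charts.} The problem is therefore to find good coordinates in $\mathcal A$. Let $G$ be the simply connected Lie group of $\g$. We call a holomorphic map $\phi:\C^n\to G$ {\it elementary} if its matrix entries in every finite-dimensional representation of $G$ belong to $\E_n$. Constant maps and the maps $\exp(x_iY)$ are elementary. Products and inverses of elementary maps are elementary, and so are their images under homomorphisms of simply connected groups. If $G$ is semisimple and $\psi:(\C^*)^n\to G$ is a morphism of varieties, then $\psi(e^{x_1},\dots,e^{x_n})$ is elementary.

Denote by $\tau_\phi(x)\subset\g$ the image of the form $d\phi\,\phi^{-1}$ at $x$. For a product $\phi'(x')\phi(x)$ of maps in separate variables we have
\begin{equation}\label{prod}
\tau_{\phi'\phi}=\tau_{\phi'}+\Ad(\phi')\tau_\phi .
\end{equation}

\Defi A {\it chart} for a pair $(\g,\fk)$ of codimension $n$ is an elementary map $\phi:\C^n\to G$ such that $\tau_\phi(x)+\fk=\g$ for all $x\in\C^n$.

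\medskip

If $\phi$ is a chart for $(\g,\fk)$ and $g\in G$, then $\phi g$ is a chart for $(\g,\fk)$, and $g\phi$ is a chart for $(\g,\Ad(g)\fk)$.

\Prop\label{real} {\it A pair with a chart has a realization with coefficients in $\E_n$ that is transitive at every point of $\C^n$.}

\Proof We may assume that $\phi(0)=e$. Let $K$ be the simply connected group of $\fk$. The map $K\times\C^n\to G$, $(k,x)\mapsto k\phi(x)$, is a local biholomorphism. Left invariant vector fields on $G$ lift to $K$-invariant fields on $K\times\C^n$, and these descend to $\C^n$. We obtain a homomorphism $Y\mapsto\widehat Y=\sum a_i\,\partial/\partial x_i$, where
\begin{equation}\label{cramer}
\sum_i a_i\,\frac{\partial\phi}{\partial x_i}\,\phi^{-1}\equiv\Ad(\phi)Y\pmod{\fk}.
\end{equation}
It is a realization, and it is transitive everywhere. Computing in a faithful representation (Ado's theorem), we see that the linear system (\ref{cramer}) has coefficients in $\E_n$. Its determinant has no zeros, so $a_i\in\E_n$ by Lemma \ref{unit}. $\Box$

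\medskip

A subalgebra $\fs\subset\g$ is called a {\it supplement} of $\fk$ if $\fs+\fk=\g$. The next lemma contains the two standard reductions, cf. \cite{D1}.

\Lemma\label{chain} {\it {\rm(1)} Let $\fk\subset\fh\subset\g$. If $\phi'$ is a chart for $(\fh,\fk)$ and $\phi$ is a chart for $(\g,\fh)$, then $\phi'\phi$ is a chart for $(\g,\fk)$.

{\rm(2)} If $\fs$ is a supplement of $\fk$, then a chart for $(\fs,\fs\cap\fk)$ is a chart for $(\g,\fk)$.}

\Proof By (\ref{prod}), $\fk+\tau_{\phi'\phi}=\fh+\Ad(\phi')\tau_\phi=\Ad(\phi')(\fh+\tau_\phi)=\g$. This proves (1). In (2) we have $\fk+\tau_\phi=\fk+\fs=\g$. In both cases the number of variables is $\dim\g/\fk$. $\Box$

\Sub{2.3 Reduction to critical pairs.} We shall prove by induction on $\dim\g$ that every pair has a chart. {\it Until the end of Section 4 we assume that all pairs $(\g',\fk')$ with $\dim\g'<\dim\g$ have charts.}

We call $(\g,\fk)$ {\it critical} if $\g$ is simple, $\fk$ is a maximal subalgebra, $\fk$ is semisimple, and $\fk$ has no supplement other than $\g$. A symmetric pair is not critical, because the Iwasawa decomposition gives a solvable supplement.

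\Prop\label{red} {\it If all critical pairs $(\g,\fk)$ have charts, then all pairs $(\g,\fk)$ have charts.}

\Proof By Lemma \ref{chain} we may assume that $\fk$ is maximal and has no proper supplement. Then $\fk$ contains every proper ideal of $\g$, since an ideal not contained in $\fk$ is a supplement.

If $\g$ is solvable, it has an ideal of codimension one, which must be $\fk$. Any $Y\notin\fk$ gives the chart $\exp(x_1Y)$.

Otherwise the radical lies in $\fk$. A Levi subalgebra is then a supplement, so $\g$ is semisimple. It is not a sum of proper ideals, so it is simple. A maximal subalgebra of $\g$ is parabolic or reductive in $\g$ \cite[VIII, \S10]{Bou}. A reductive one with non-zero centre would lie properly in a proper parabolic subalgebra. A parabolic one is supplemented by the opposite nilradical. Hence $\fk$ is semisimple and the pair is critical. $\Box$

\Head{3. Classical Lie algebras}

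The next lemma uses the tangent space of an orbit of $\fk$ in another homogeneous space of $\g$.

\Lemma\label{osc} {\it Let $\fq\subset\g$ be a proper subalgebra. Put $W=\fq+\fk$ and $\fq'=\{X\in\fq\mid[X,W]\subset W\}$. Suppose that there are subalgebras $\fc\subset\g$ and $\fs\subset\fq$ such that
$$
\fc\oplus W=\g,\qquad \fs+\fq'=\fq,\qquad[\fs,\fc]\subset\fc .
$$
Then $(\g,\fk)$ has a chart.}

\Proof We may assume that $\fq\neq0$, so that $\fc\ne\g$; this is the only case that we use, and for $\fq=0$ and $\fk\ne0$ we also have $\fc\ne\g$. (If $\fq=\fk=0$, choose any non-zero proper subalgebra and apply Lemma \ref{chain}(1), or use $\exp(x_1Y)$ when $\dim\g=1$.) Note that $\fq\cap\fk\subset\fq'$. By induction there are charts $\phi_1$, $\phi_2$, $\phi_3$ for $(\fc,0)$, $(\fs,\fs\cap\fq')$, $(\fq',\fq\cap\fk)$. By Lemma \ref{chain}, $\phi_3\phi_2$ is a chart for $(\fq,\fq\cap\fk)$. Put $\phi=\phi_3\phi_2\phi_1$. It depends on $\dim\g/W+\dim W/\fk$ variables. Since $\Ad(\phi_2)$ preserves $\fc$ and $\Ad(\phi_3)$ preserves $W$, formula (\ref{prod}) gives
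$$
\fk+\tau_\phi=W+\Ad(\phi_3\phi_2)\fc=\Ad(\phi_3)(W+\fc)=\g.\quad\Box
$$

\Prop\label{class} {\it Every critical pair with $\g$ classical has a chart.}

\Proof Let $\g$ be $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ with $\dim V\ge5$, or $\mathfrak{sp}(V)$ with $\dim V\ge4$. Let $\fq$ be the stabilizer of a line $\C v$, isotropic in the orthogonal case. Write $\g=\bigoplus\g_j$ for the usual grading with $\fq=\g_{\ge0}$, and put $T=\g_{-1}$. For a subspace $\fa\subset T$ let $\St(\fa)$ be its stabilizer in $\g_0$. In each case we shall have $W=\fa\oplus\fq$ with $\fa\subset T$, so that $\fq'=\St(\fa)\oplus\g_{>0}$. By Lemma \ref{osc} with $\fs=\St(\fc_1)$ and $\fc=\fc_1\oplus\g_{<-1}$, it suffices to find a subspace $\fc_1$ with
\begin{equation}\label{compl}
\fa\oplus\fc_1=T,\qquad\St(\fa)+\St(\fc_1)=\g_0 .
\end{equation}

Let $\g=\mathfrak{sl}(V)$. Here $\g_{<0}=T$ and $\g_0=\mathfrak{gl}(T)$, and any complement $\fc_1$ of $\fa$ satisfies (\ref{compl}).

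Let $\g=\mathfrak{so}(V)$. Here $\g_{<0}=T$ and $\g_0=\C\oplus\mathfrak{so}(T)$. Condition (\ref{compl}) does not change when both subspaces are replaced by their orthogonal complements. We may therefore assume that $d=\dim T/\fa\le\frac12\dim T$. The $O(T)$-module $\bigwedge^dT$ is irreducible, so it is spanned by the top exterior powers of isotropic $d$-planes. One of these has non-zero image in $\bigwedge^d(T/\fa)$. Thus $\fa$ has an isotropic complement $\fc_1$. Identifying $\mathfrak{so}(T)$ with $\bigwedge^2T$, we have $\bigwedge^2\fa\subset\St(\fa)$ and $\fc_1\wedge T\subset\St(\fc_1)$. These two subspaces span $\bigwedge^2T$, and (\ref{compl}) follows.

Let $\g=\mathfrak{sp}(V)$, with form $\omega$. The $\fk$-module $V$ is irreducible. Indeed, a minimal submodule is isotropic or non-degenerate, so if it were proper, $\fk$ would be parabolic or symmetric. Take for $v$ a highest vector of $\fk$. The subspace $\fk v$ is stable under the Borel subalgebra of $\fk$. If $\omega(\fk v,v)\ne0$, then $\fk v$ contains a lowest vector, so $\fk v=V$ and $\fq$ is a supplement, which is excluded. Hence $\omega(\fk v,v)=0$. It follows that
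$$
2\omega(Xv,Yv)=\omega([X,Y]v,v)=0\quad\text{for }X,Y\in\fk .
$$
The map $X\mapsto Xv$ identifies $\g/\fq$ with $V/\C v$ and $T$ with $v^\perp/\C v$. So $W=\fa\oplus\fq$, where $\fa$ is isotropic in the symplectic space $T$. Choose an isotropic subspace $\fa'$ dual to $\fa$ and put $\fc_1=(\fa')^\perp$. Then $\St(\fa)$ and $\St(\fc_1)$ are opposite parabolic subalgebras of $\g_0=\C\oplus\mathfrak{sp}(T)$, which proves (\ref{compl}). $\Box$

\Head{4. Exceptional Lie algebras}

In this section $\g$ is exceptional and $(\g,\fk)$ is critical. Let $\langle\,,\rangle$ be the Killing form of $\g$. Then $\g=\fk\oplus\fm$, where $\fm=\fk^\perp$.

We use Dynkin's classification \cite{Dyn}, see also \cite{Se}, in the following form. A maximal subalgebra of an exceptional algebra that is semisimple, is not symmetric, and has no ideal of type $A_1$ is of one of the following types:
\begin{equation}\label{list}
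\begin{array}{c|l}
\g&\fk\\ \hline
G_2&A_2\\
F_4&A_2A_2\\
E_6&A_2A_2A_2,\ \ A_2G_2,\ \ A_2,\ \ G_2\\
E_7&A_2A_5,\ \ A_2,\ \ G_2C_3\\
E_8&A_2E_6,\ \ B_2,\ \ G_2F_4,\ \ A_8,\ \ A_4A_4 .
\end{array}
\end{equation}
The subalgebras $A_8$ and $A_4A_4$ of $E_8$ are unique up to conjugacy. We also need three branching rules \cite{Dyn, MP}. For $G_2\subset E_6$, the module $\fm$ is irreducible of dimension $64$, and its highest weight is the sum of the fundamental weights. For $G_2C_3\subset E_7$ we have $\fm=\C^7\otimes\bigwedge^2_0\C^6$. For $G_2F_4\subset E_8$ we have $\fm=\C^7\otimes\C^{26}$.

The pair $(G_2,A_2)$ is not critical. Indeed, the group $SL_3$ has the open orbit $t\ne0$ in the quadric
$$
\{\xi(v)=t^2\}\subset\mathbb P(\C^3\oplus\C^{3*}\oplus\C),
$$
on which $G_2$ acts transitively. So a parabolic subalgebra is a supplement.

\Sub{4.1 Slices in the big cell.} Let $h\in\fk$ be a non-zero semisimple element with integer eigenvalues on $\g$. It defines a grading $\g=\bigoplus\g_j$. For a graded subspace $B$ we write $B_+$, $B_0$, $B_-$ for its parts of positive, zero and negative degree. Let $U_+$, $L$, $U_-$ be the connected subgroups of $G$ with Lie algebras $\g_+$, $\g_0$, $\g_-$. Put
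$$
\Omega=U_+U_-L,\qquad \mu(g)=\Ad(g)h,\qquad \eta(g)=\langle\mu(g),\cdot\,\rangle|_{\g_+}\in\g_+^* .
$$
The set $\Omega$ is open in $G$. For $g=uvl\in\Omega$ we have
\begin{equation}\label{mu}
\Ad(u^{-1})\mu(g)=h+y,\qquad y=\Ad(v)h-h\in\g_- ,
\end{equation}
and $v\mapsto y$ is an isomorphism $U_-\to\g_-$. Since $\eta(w)=\langle y,\Ad(u^{-1})w\rangle$, the map $g\mapsto(u,\eta,l)$ is an isomorphism of varieties $\Omega\to U_+\times\g_+^*\times L$. In these coordinates, left multiplication by $u'\in U_+$ and by $l'\in L$ sends $(u,\eta,l)$ to
\begin{equation}\label{act}
(u'u,\,u'\eta,\,l)\qquad\text{and}\qquad(l'ul'^{-1},\,l'\eta,\,l'l)
\end{equation}
respectively. Right multiplication by $L$ changes neither $u$ nor $\mu$.

Let $\fr$ be either $0$ or $\fk_0$, and put $\fp=\fr\oplus\fk_+$. Suppose that a subspace $\fa\subset\g_+$ and a form $\chi\in\fa^*$ satisfy
\begin{equation}\label{data}
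\dim\fa=\dim\fk/\fp,\qquad[\fp,\fa]\subset\ker\chi\subset\fa .
\end{equation}
Put $N=\{\eta\in\g_+^*\mid\eta|_\fa=\chi\}$. For $(m,\eta)\in\fm_+\times N$ let $g(m,\eta)\in\Omega$ be the point with coordinates $(\exp m,\eta,e)$. Let $J(m,\eta)$ be the determinant, in fixed bases, of the pairing
\begin{equation}\label{pair}
\fk/\fp\times\fa\to\C,\qquad(X,a)\mapsto\langle\mu(g(m,\eta)),[X,a]\rangle .
\end{equation}
This pairing is well defined by (\ref{data}).

\Lemma\label{slice} {\it If $\{J\ne0\}\subset\fm_+\times N$ admits an \'etale torus, then $(\g,\fk)$ has a chart.}

\Proof Let $\psi$ be an \'etale torus in $\{J\ne0\}$. By induction there is a chart $\phi_0$ for $(\g_0,\fr)$. Put $\phi(x,x')=g(\psi(e^x))\,\phi_0(x')$. This map is elementary, and the number of its variables is
$$
\dim\fm_++(\dim\g_+-\dim\fa)+(\dim\g_0-\dim\fr)=\dim\g-\dim\fk .
$$
It takes values in $Z=U_+\times N\times L$. By (\ref{data}), the vector fields of left multiplication by $\fp$ are tangent to $Z$.

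These fields and the image of $d\phi$ span the tangent space of $Z$ at each point $\phi(x,x')$. Indeed, the variables $x$ give all directions along $\exp(\fm_+)\times N$. By (\ref{act}), $\fk_+$ gives the remaining directions in $U_+$. Here we use that the differential of $\exp$ at $m$, translated to the identity, is
$$
D_m=\sum_{j\ge0}\frac{(\ad m)^j}{(j+1)!},
$$
and that $\fk_++D_m\fm_+=\g_+$ because $D_m-1$ raises degrees. Finally, $\fr$ and the variables $x'$ give all directions in $L$, since $\phi_0$ is a chart.

The submanifold $Z$ is defined by the equations $\langle\mu,a\rangle=\chi(a)$, $a\in\fa$. The derivative of $\langle\mu,a\rangle$ along $X\in\fk$ is $-\langle\mu,[X,a]\rangle$. Thus $J\ne0$ means that $\fk/\fp$ maps isomorphically onto the normal space of $Z$. Hence $\fk+\tau_\phi=\g$. $\Box$

\Sub{4.2 Slices attached to a simple ideal.} Let $\ff$ be a simple ideal of $\fk$ and let $h\in\ff$. We take
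$$
\fr=\fk_0,\qquad\fa=\fk_+=\ff_+,\qquad\chi=0 .
$$
The equations of $Z$ are then those that define the Grothendieck--Springer map of $\ff$. Put $M=\fm_+$, $s=\dim M-\dim\ff_0$, and
$$
\Delta(Y)=\det(\ad Y|_{\ff_+}),\qquad Y\in\ff_0 .
$$
Fix a basis $(Y_i)$ of $\ff_0$.

\Lemma\label{spr} {\it The pair $(\g,\fk)$ has a chart if the following conditions hold.

{\rm(a)} There are a torus $S$, an \'etale morphism $\sigma:S\to M$ and morphisms $w_1,\dots,w_s:S\to M$ such that the vectors $[Y_i,\sigma]$, $w_j$ form a basis of $M$ at every point of $S$.

{\rm(b)} The variety $\{\Delta\ne0\}\times\C^s$ admits an \'etale torus.}

\Proof On $Z$, the $\ff$-component of $\mu$ is orthogonal to $\ff_+$, so it lies in $\ff_0\oplus\ff_+$. Let $\mu_0$ be its part in $\ff_0$. We have $\langle\mu,[X,a]\rangle=\langle[a,\mu],X\rangle$, and $\fk/\fp\simeq\ff_-$ is dual to $\ff_+$. Hence $J$ is a non-zero constant times $\Delta(\mu_0)$.

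Let $u=\exp m$ and $Y\in\ff_0$. By (\ref{mu}), $\langle\mu,\Ad(u)Y\rangle=\langle h,Y\rangle$. Moreover $Y-\Ad(u)Y=D_m[Y,m]$. Therefore
\begin{equation}\label{moment}
\langle\mu_0,Y\rangle=\langle h,Y\rangle+\eta'([Y,m]),\qquad\text{where }\eta'=\eta\circ D_m|_M\in M^* .
\end{equation}
Since $N=(\g_+/\fk_+)^*$ and $D_m-1$ raises degrees, $(m,\eta)\mapsto(m,\eta')$ is an isomorphism $M\times N\to M\times M^*$.

Substitute $m=\sigma$. By (a) and (\ref{moment}), the functions $\mu_0$ and $\eta'(w_j)$ identify $S\times M^*$ with $S\times\ff_0\times\C^s$. We obtain an \'etale morphism
$$
S\times\{\Delta\ne0\}\times\C^s\to\{J\ne0\}.
$$
Now apply (b) and Lemma \ref{slice}. $\Box$

\medskip

Condition (a) holds if $M$ has a {\it linear slice}. By this we mean an affine subspace $\Sigma\subset M$, with direction $\Sigma_0$, such that $Y\mapsto[Y,m]$ is an isomorphism $\ff_0\to M/\Sigma_0$ for all $m\in\Sigma$. Indeed, let $H\subset G$ be the connected reductive subgroup with Lie algebra $\ff_0$. The action map $H\times\Sigma\to M$ is \'etale. Compose it with an \'etale torus in $H\times\Sigma$, and take for $w_j$ the translates by $H$ of a basis of $\Sigma_0$.

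For (b) we use the following two lemmas.

\Lemma\label{sp} {\it The set $\{(t,X)\in\C\oplus\mathfrak{sp}_{2r}\mid t\det(t+X)\ne0\}$ admits an \'etale torus.}

\Proof Up to a constant, $\det(t+X)=\det(tI'+B)$, where $I'$ is a fixed skew-symmetric matrix and $B$ runs over the symmetric matrices. Apply Lemma \ref{tri} with $J_0=1$. The $J_i$ are the leading principal minors, the $z_i$ are the diagonal entries of $B$, and the $y_j$ are $t$ and the entries of $B$ above the diagonal. $\Box$

\medskip

For $X\in\mathfrak{sp}_6$ with eigenvalues $\pm\lambda_1,\pm\lambda_2,\pm\lambda_3$, put
$$
P(X)=\prod_i(1-\lambda_i^2),\qquad Q(X)=\prod(1\pm\lambda_1\pm\lambda_2\pm\lambda_3),
$$
where the second product has eight factors.

\Lemma\label{ff} {\it The variety $\{X\in\mathfrak{sp}_6\mid P(X)Q(X)\ne0\}\times\C^{18}$ admits an \'etale torus.}

\Proof Let $p_1,p_2,p_3$ be the elementary symmetric functions of the $\lambda_i^2$, and put $b=(1-p_1)^2-4p_2$. The product of the four factors of $Q$ with an even number of minus signs is $b+8\lambda_1\lambda_2\lambda_3$. Hence
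$$
P=1-p_1+p_2-p_3,\qquad Q=b^2-64p_3,
$$
and
$$
64P-Q=yz,\qquad y=4-4p_1-b,\quad z=20-4p_1+b .
$$
The functions $y,z,Q$ are polynomial coordinates on the space $\C^3$ of the $p_i$. Thus $C=\{yPQ\ne0\}\subset\C^3$ is a torus, with coordinates $y,P,Q$.

Let $\kappa:\C^3\to\mathfrak{sp}_6$ be Kostant's section \cite{Ko2}, so that $p_i(\kappa(c))=c_i$. The map $(g,c)\mapsto\Ad(g)\kappa(c)$ is a submersion. The kernel of its differential at $(e,c)$ is the centralizer of $X=\kappa(c)$, which has the basis $X,X^3,X^5$. In a weight basis of $V=\C^6$, the matrix $X$ has constant non-zero entries on the first subdiagonal and zeros below it. If $\xi\in V^*$ is the last coordinate, it follows that $\xi,\xi X,\dots,\xi X^5$ is a basis of $V^*$ for every $c$. Put
$$
\Sigma=\{(c,v_1,v_2,v_3)\in C\times(\ker\xi)^3\mid\det(\xi X^{2j-1}v_i)_{1\le i,j\le3}\ne0\}.
$$
Using the coordinates $\xi X^jv_i$, we get $\Sigma\simeq C\times GL_3\times\C^6$. The morphism
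$$
Sp_6\times\Sigma\to\mathfrak{sp}_6\times V^3,\qquad(g,c,v_i)\mapsto(\Ad(g)\kappa(c),gv_i),
$$
is \'etale, because at points of $\Sigma$ the centralizer of $X$ maps isomorphically onto $(V/\ker\xi)^3$. Its image lies in $\{PQ\ne0\}\times V^3$, and $Sp_6\times\Sigma$ admits an \'etale torus. $\Box$

\Prop\label{small} {\it The pair $(\g,\fk)$ has a chart if $\fk$ has a simple ideal $\ff$ of type $A_1$, $A_2$ or $B_2$, or if $\fk$ is $G_2C_3\subset E_7$ or $G_2F_4\subset E_8$.}

\Proof We check the conditions of Lemma \ref{spr}. Note first that $\fm$ contains no trivial $\ff$-submodule. Indeed, the sum of $\ff$ and its centralizer is a proper subalgebra containing $\fk$, so it equals $\fk$.

\smallskip
{\it Type $A_1$.} Let $h$ be the coroot. Then $\ff_0=\C h$ and $\Delta(th)=2t$, so (b) holds. We have $M\ne0$. Setting one coordinate in an eigenbasis of $M$ equal to $1$ gives a linear slice.

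\smallskip
{\it Types $A_2$ and $B_2$.} By the previous case we may assume that $\fk$ occurs in (\ref{list}). Choose a simple root $\gamma$ of $\ff$ and a dominant $h$ with $\gamma(h)=0$. Then $\ff_0=\C h\oplus\mathfrak{sl}_2\simeq\mathfrak{gl}_2$. As an $\mathfrak{sl}_2$-module, $\ff_+$ is $\C^2$, $\C^2\oplus\C$ or $S^2\C^2$. Under a suitable identification of $\ff_0$ with $\mathfrak{gl}_2$, the polynomial $\Delta$ is therefore proportional to $\det$ or to $\tr\cdot\det$. So (b) follows from Lemma \ref{sp} with $r=1$.

Each irreducible $\ff$-summand of $\fm$, of highest weight $\lambda$, contributes to $M$ an irreducible $\ff_0$-summand of dimension $k+1$, where $k=\lambda(\gamma^\vee)$. We claim that $\gamma$ can be chosen so that either one of these summands has $k\ge3$, or two of them have $k\ge1$. Otherwise, in terms of Dynkin labels, $\fm$ is $V(a,b)$ or $V(a,0)\oplus V(0,b)$ with $a,b\le2$. Then $\dim\fm\le27$ for $A_2$ and $\dim\fm\le81$ for $B_2$. But in (\ref{list}), with $\g\ne G_2$, we have $\dim\fm\ge36$ in the first case and $\dim\fm=238$ in the second. This proves the claim.

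Let $e,\gamma^\vee,f$ be the standard basis of $\mathfrak{sl}_2$. On a summand with parameter $k$ let $a_0,\dots,a_k$ be the coordinates in a basis of weights $k,k-2,\dots,-k$. The element $h$ acts on it by a scalar $c>0$. We use primes for a second summand. In each case four equations define a linear slice.

If $k\ge3$, take $(a_0,a_1,a_2,a_3)=(0,1,0,1)$. On this subspace the derivatives of the four coordinates along $e$, $f$, $h$, $\gamma^\vee$ are
$$
(c_1,0,*,*),\quad(0,0,c_2,0),\quad(0,c,0,c),\quad(0,k-2,0,k-6),
$$
with $c_1c_2\ne0$. They are linearly independent.

If $k=2$ and $k'\ge1$, take $(a_0,a_1,a_2)=(0,1,0)$ and $a'_0=1$. The elements $e,f,h$ move the first three coordinates independently. The element $\gamma^\vee$ fixes them and moves $a_0'$.

If $k=k'=1$, take $(a_0,a_1)=(1,0)$ and $(a_0',a_1')=(0,1)$. Among these coordinates, $f$ moves only $a_1$ and $e$ moves only $a_0'$. The derivatives of $(a_0,a_1')$ along $h$ and $\gamma^\vee$ are $(c,c')$ and $(1,-1)$, which are independent.

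\smallskip
{\it The subalgebras $G_2C_3$ and $G_2F_4$.} Let $\ff$ be $C_3$ or $F_4$ respectively, and let $h$ be the coroot of its highest root. Then $\ff_0=\C h\oplus\mathfrak{sp}(V)$, where $\dim V=4$ or $6$. The positive part of the $\ff$-module $\bigwedge^2_0\C^6$, respectively $\C^{26}$, is $V$, in degree one. So $M=V^{\oplus7}$. Write $M=\End V\oplus M'$, where $\ff_0\subset\End V$ acts on the first summand by left multiplication. Let $\sigma$ be an \'etale torus in $GL(V)\times M'$. At the point $(g,m')$ take for the $w_j$ a basis of $M'$ and the vectors $(Y'g,0)$, where $Y'$ runs over a basis of a complement of $\ff_0$ in $\End V$. This proves (a).

For $C_3$ we have $\ff_1=V$ and $\ff_2=\C$. Thus $\Delta(th+X)=2t\det(t+X)$, and (b) follows from Lemma \ref{sp}.

For $F_4$ we have $\ff_2=\C$, and $\ff_1$ is the $14$-dimensional $\mathfrak{sp}_6$-module with weights $\pm\lambda_i$ and $\pm\lambda_1\pm\lambda_2\pm\lambda_3$. Thus $\Delta(t(h+X))=2t^{15}P(X)Q(X)$, and $\{\Delta\ne0\}\simeq\C^*\times\{PQ\ne0\}$. Since $s=42-22\ge18$, (b) follows from Lemma \ref{ff}. $\Box$

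\Sub{4.3 The three remaining pairs.} The first two are handled by a graded form of Kostant's transversal slice, cf. \cite{Ko2, Pa}.

\Prop\label{eight} {\it The pairs $(E_8,A_8)$ and $(E_8,A_4A_4)$ have charts.}

\Proof Let $h$ be the element of a Cartan subalgebra of $E_8$ on which all simple roots equal $1$. Let $f\in\g_{-1}$ be the sum of the negative simple root vectors. By \cite{Ko1}, for $j\ge0$ the map $\ad f:\g_{-j}\to\g_{-j-1}$ is surjective, and $\dim\g_j$ is the number of exponents that are $\ge j$. The exponents are $1,7,11,13,17,19,23,29$.

For $d=3$ and $d=5$, the subalgebra $\bigoplus_i\g_{di}$ is the fixed subalgebra of an automorphism of order $d$. Its dimension is $80$ and $48$ respectively. By the classification of such automorphisms \cite[Ch. 8]{Kac}, it is of type $A_8$ and $A_4A_4$ respectively. We may therefore take it as $\fk$. No exponent is divisible by $d$, so $\ad f:\g_{-di}\to\g_{-di-1}$ is bijective for all $i\ge0$. Put
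$$
\fr=0,\qquad\fa=\bigoplus_{j\ge0}\g_{dj+1},\qquad\chi=\langle f,\cdot\,\rangle .
$$
Then (\ref{data}) holds, and $\fk/\fp\simeq\bigoplus_{i\ge0}\g_{-di}$.

Let $X\in\g_{-di}$ and $a\in\g_{dj+1}$. If $j>i$, then $[X,a]\in\ker\chi$, so the pairing (\ref{pair}) is zero. If $j=i$, it equals $\langle f,[X,a]\rangle=\langle[f,X],a\rangle$, which is non-degenerate. The matrix of (\ref{pair}) is thus block triangular, and $J$ is a non-zero constant. Apply Lemma \ref{slice}. $\Box$

\Prop\label{six} {\it The pair $(E_6,G_2)$ has a chart.}

\Proof Let $\alpha$ and $\beta$ be the short and long simple roots of $\fk$, and write $(i,j)$ for $i\alpha+j\beta$. Define $h$ by $\alpha(h)=1$, $\beta(h)=0$, so that the weight $(i,j)$ has degree $i$. For a positive root $\gamma$ let $f_\gamma$ be a root vector of $-\gamma$. The highest vector $v$ of $\fm$ has weight $(5,3)$. Let $\fa$ be spanned by
$$
a_1=v,\quad a_2=f_\beta v,\quad a_3=f_\alpha v,\quad a_4=f_\beta f_\alpha v,\quad a_5=f_\beta^2f_\alpha v .
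$$
The vectors $a_1,a_2$ span $\fm_5$, and $a_3,a_4,a_5$ span an irreducible $\fk_0$-submodule of $\fm_4$. Hence (\ref{data}) holds with $\fr=\fk_0$ and $\chi=0$.

The space $\fk/\fp$ has the basis $f_{\gamma_1},\dots,f_{\gamma_5}$, where the $\gamma_j$ are the roots in the top row of the table below. The left column gives the weight of $a_i$, and the body gives the weight of $f_{\gamma_j}a_i$:
$$
\begin{array}{c|ccccc}
&(1,1)&(1,0)&(2,1)&(3,1)&(3,2)\\ \hline
(5,3)&(4,2)&(4,3)&(3,2)&(2,2)&(2,1)\\
(5,2)&(4,1)&(4,2)&(3,1)&(2,1)&(2,0)\\
(4,3)&(3,2)&(3,3)&\mathbf{(2,2)}&(1,2)&(1,1)\\
(4,2)&(3,1)&(3,2)&(2,1)&\mathbf{(1,1)}&(1,0)\\
(4,1)&(3,0)&(3,1)&(2,0)&(1,0)&\mathbf{(1,-1)}
\end{array}
$$
All these vectors lie in $\g_+$. So $J=\det\big(\eta(f_{\gamma_j}a_i)\big)$ is a polynomial on $N=(\g_+/\fa)^*$. Let $J^{(i)}$ be the leading principal minor of size $i$.

The highest weight is regular, so the weight space $(4,2)$ of $\fm$ has the basis $f_\alpha f_\beta v$, $f_\beta f_\alpha v$. Put $y=\eta(f_\alpha f_\beta v)$. The first two diagonal entries are non-zero multiples of $y$, and $\eta(f_\alpha a_1)=\eta(a_3)=0$. Thus $J^{(2)}$ is a non-zero multiple of $y^2$.

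For $i=3,4,5$ put $z_i=\eta(f_{\gamma_i}a_i)$. With $\alpha$ of length one, the scalar products of $\gamma_i$ with the weight of $a_i$ are $2$, $3$, $3/2$. They are positive, so $f_{\gamma_i}a_i\ne0$. These vectors have degree at most two, so they do not lie in $\fa$. By the table, the weight of $f_{\gamma_i}a_i$ occurs nowhere else in the leading block of size $i$. Complete $y,z_3,z_4,z_5$ to a system of linear coordinates on $N$ given by weight vectors of $\g_+/\fa$. Then
$$
J^{(i)}=J^{(i-1)}z_i+R_i\qquad(i=3,4,5),
$$
where $R_i$ does not involve $z_i,\dots,z_5$. Apply Lemmas \ref{tri} and \ref{slice}. $\Box$

\Head{5. The main results}

Propositions \ref{small}, \ref{eight} and \ref{six} cover all subalgebras with an ideal of type $A_1$ and all critical pairs in (\ref{list}). Together with Propositions \ref{red} and \ref{class}, they complete the induction, so every pair has a chart. Propositions \ref{uniq} and \ref{real} now give the following theorem.

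\Theorem\label{main} {\it Lie's conjecture is true. Every pair of codimension $n$ has a realization with coefficients in $\E_n$ that is transitive at every point of $\C^n$. Every finite-dimensional transitive Lie algebra of formal vector fields is brought to this form by a formal change of coordinates.}

\medskip

If the given vector fields are holomorphic, the change of coordinates can be taken holomorphic, since both realizations then integrate to the same local coset space.

Realizations of pairs of Lie superalgebras are defined in the same way, with additional odd variables.

\Theorem {\it Let $\g$ be a finite-dimensional Lie superalgebra and $\fk$ a subalgebra of codimension $n|q$. Then $(\g,\fk)$ has a realization on $\C^{n|q}$ with coefficients in $\E_n\otimes\bigwedge(\theta_1,\dots,\theta_q)$.}

\Proof Let $G$ and $K$ be the complex Lie supergroups that correspond by \cite{Kos, V} to $\g$, $\fk$ and the simply connected groups of their even parts. Choose a chart $\phi$ for $(\g_{\bar0},\fk_{\bar0})$ with $\phi(0)=e$, and a basis $Y_1,\dots,Y_q$ of a complement of $\fk_{\bar1}$ in $\g_{\bar1}$. Put
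$$
\Psi(x,\theta)=\exp(\theta_1Y_1)\cdots\exp(\theta_qY_q)\,\phi(x).
$$
The entries of $\Ad(\Psi)$ and of $d\Psi\,\Psi^{-1}$ lie in $\E_n\otimes\bigwedge(\theta)$. At $\theta=0$ the latter form equals $\sum d\theta_j\,Y_j+d\phi\,\phi^{-1}$, which is an isomorphism onto $\g/\fk$. By the inverse function theorem, $K\times\C^{n|q}\to G$ is a local isomorphism. As in Proposition \ref{real}, we get a realization whose coefficients solve the system (\ref{cramer}) with $\Psi$ in place of $\phi$. By Lemma \ref{unit}, the matrix of this system is invertible over $\E_n$ modulo the nilpotent ideal generated by the $\theta_j$. Hence it is invertible over $\E_n\otimes\bigwedge(\theta)$. $\Box$

\Theorem\label{alg} {\it Let $G$ be a connected complex linear algebraic group and $K$ a closed subgroup of codimension $n$. There is a morphism $(\C^*)^n\to G$ whose composition with $G\to K\backslash G$ is \'etale. In particular, $(\g,\fk)$ is realized by vector fields on $(\C^*)^n$ whose coefficients are Laurent polynomials.}

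\Proof Repeat the induction with morphisms from tori in place of elementary maps, allowing only algebraic subalgebras, ideals and supplements. Lemma \ref{chain} is unchanged. In Proposition \ref{red}, a non-trivial connected solvable group has a closed connected normal subgroup of codimension one. Its Lie algebra is spanned by those of subgroups isomorphic to $\C$ or $\C^*$, and both of these groups admit an \'etale torus. The radical, the Levi subalgebras and the maximal subalgebras of a simple Lie algebra are algebraic, so the rest of that proof applies. For simple $G$ we may pass to the simply connected cover. All subalgebras and supplements used in Sections 3 and 4 are algebraic. The charts built there are products of charts given by induction and of morphisms from tori. $\Box$

\medskip

As an illustration of Section 3, let $G=PGL_{d+1}$ and let $K=PGL_2$ be the stabilizer of a rational normal curve of degree $d\ge2$. Then $K\backslash G$ is the space of all such curves in $\mathbb P^d$. In Lemma \ref{osc}, the factor $\phi_1$ chooses a point on a fixed hyperplane, and $\phi_2$ chooses a direction at this point transversal to the hyperplane. The factor $\phi_3$ chooses a curve with this tangent direction. Thus the chart parametrizes curves with a marked simple point of intersection with the hyperplane.

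This example shows that our charts need not be injective. Accordingly, Theorem \ref{alg} does not decide whether $K\backslash G$ is rational for connected $K$. That question is studied by Chin and Zhang \cite{CZ}, who prove rationality in small dimensions and for several classes of subgroups. Lie's problem allows arbitrary \'etale coverings, and we have used this freedom throughout.

\end{document}
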